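\documentclass[10pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[english]{babel}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\mR}{\mathbb{R}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\mE}{\mathbb{E}}
\newcommand{\mP}{\mathbb{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{The phase transition of the $H^{2|2n}$ sigma models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $H^{2|2n}$ model is the lattice sigma model with values in the hyperbolic form of the supersphere in $\mR^{3|2n}$. On $\mZ^d$ with $d\ge3$, an ordered phase has been established for $n=1$ and $n=2$, and exponential decay for general $n$ when the inverse temperature $\beta$ is of order $1/n$. We prove that there is a phase transition for every $n\ge3$ and locate it up to an error which does not depend on $n$. Let $g_d$ be the lattice Green function at the origin. Correlations decay exponentially if $\beta<(2n-5)g_d$. If $\beta>(2n+1)g_d$, the symmetry is spontaneously broken and there is a massless mode. The underlying result holds on every finite graph: the magnetization lies between those of the spherical models with parameters $2n+1$ and $2n-5$. It also determines the limit $n\to\infty$ at all temperatures. The proofs use variables which can be viewed as conjugate to the norm squared in the Howe dual $\mathfrak{sl}_2$ of the orthosymplectic superalgebra.
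\end{abstract}

\noindent\textbf{MSC 2020 :} 82B20, 82B26, 60K35, 58C50\\
\textbf{Keywords :} supersphere, hyperbolic sigma model, Howe dual pair, spontaneous symmetry breaking, spherical model

\section{Introduction}

Lattice spin systems with values in the hyperbolic superspace $H^{2|2n}$ continue the $O(N)$ model to the value $N=3-2n$. Two members of this family have been studied in depth. The case $n=1$ is Zirnbauer's model for the Anderson transition \cite{Zi}. Disertori, Spencer and Zirnbauer \cite{DSZ} constructed its low temperature phase in dimension $d\ge3$ by an induction on scales, and its high temperature phase was treated in \cite{DS}. The case $n=2$ describes random spanning forests, see \cite{CJSSS, BCHS}. Bauerschmidt, Crawford and Helmuth \cite{BCH} proved by a renormalization group analysis that it orders at low temperature if $d\ge3$.

The models with general $n$ were introduced by Crawford \cite{Cr}, who proved polynomial bounds on correlations for $d=2$ and drew attention to the limit $n\to\infty$. For $d\ge3$ their theory is incomplete. The strongest result we know is due to Disertori, Dur\'an Fern\'andez and Fresta \cite{DDF}, who obtain exponential decay for $n>1$ and inverse temperature $\beta\le C/n$. We know of no proof of an ordered phase for any $n\ge3$. The resulting questions are formulated at the start of Section \ref{secdual}.

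We answer them by a method which has a formal parallel in Coulembier's harmonic analysis on the supersphere \cite{Co}. There, orthosymplectically invariant integration is governed by the Howe dual algebra $\mathfrak{sl}_2$, which contains the norm squared $R^2$ and depends on the superspace only through its superdimension $M$. Here, we replace each spin by a variable which can be viewed as conjugate to $R^2$. The constraint on the length of a spin then becomes a three-term recurrence with coefficients linear in $M$. Two instances of this recurrence, with coefficients $4-M=2n+1$ and $-2-M=2n-5$, lead to closed systems of inequalities.

Theorem \ref{comparison} solves these systems. On any finite graph and for $n\ge3$, the magnetization of the $H^{2|2n}$ model lies between the magnetizations of two spherical models. On $\mZ^d$ with $d\ge3$, put $g_d=(-\Delta)^{-1}(0,0)$. Theorem \ref{magn} shows that the spontaneous magnetization $m$ satisfies
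\[
\left(1-\frac{(2n+1)g_d}{\beta}\right)_+\;\le\; m^2\;\le\;\left(1-\frac{(2n-5)g_d}{\beta}\right)_+ .
\]
Theorem \ref{decay} gives exponential decay of the two-point function for $\beta<(2n-5)g_d$. Hence the transition takes place in the window
\begin{equation}
\label{window}
(2n-5)g_d\;\le\;\beta\;\le\;(2n+1)g_d ,
\end{equation}
whose width is about $1.52$ for $d=3$. In particular the disordered phase extends to $\beta$ of order $n$, far beyond the scale $1/n$ which is suggested to be optimal in \cite{DDF}. Theorem \ref{goldstone} exhibits the massless mode above the window, and Corollary \ref{largen} identifies the limit $n\to\infty$. We do not prove that the window contains only one transition point.

The low temperature results also hold for $n=2$, and the moment bound behind them holds for $n=1$. In these two cases they add an explicit range of $\beta$ to \cite{DSZ, BCH}, but they do not recover the finer asymptotics of \cite{BCH}.

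Several ingredients come from earlier work. The change of variables in Lemma \ref{density} is due to Sabot, Tarr\`es and Zeng \cite{STZ} for $n=1$, and the conditional law in Lemma \ref{onesite} is known in that case from \cite{SZ, LW}. The combination of Ward identities with effective resistances goes back to \cite{DSZ}. For a single site, Theorem \ref{comparison} reduces to known bounds on ratios of Bessel functions, see \cite{Se}. For the compact $O(N)$ model, the asymptotic position $Ng_d$ of the transition follows from \cite{FSS} and \cite{Ku}. That result relies on reflection positivity, which is not used here.

We begin by recalling the model, some facts on electrical networks and the spherical model. Next we pass to the dual variables and derive the basic inequalities. These yield the comparison theorem on finite graphs. The last section treats the lattice $\mZ^d$.

\section{Preliminaries}

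\subsection{The supersphere and the dual pair}
\label{subsuper}

Consider a flat superspace with an orthosymplectic metric. Its superdimension $M$ is the number of commuting variables minus the number of anti-commuting variables. The norm squared $R^2$ and the Laplace operator $\nabla^2$ generate a copy of $\mathfrak{sl}_2$ which commutes with the orthosymplectic superalgebra. In \cite{Co} the integral $T$ over the supersphere is described by its invariance together with the relation $T[R^2f]=T[f]$, and it is written as a flat integral against $\delta(R^2-1)$.

On functions of the radius $w$, the Laplace operator acts as $\partial_w^2+(M-1)w^{-1}\partial_w$. The invariant Gaussians
\[
p_X(w)=X^{-M/2}\exp\left(-\frac{w^2}{2X}\right),\qquad X>0,
\]
therefore satisfy
\begin{equation}
\label{heat}
2\,\partial_Xp_X=\nabla^2p_X=\left(\frac{w^2}{X^2}-\frac{M}{X}\right)p_X .
\end{equation}

There is a formal analogue for several spins with couplings $W$. Write the constraint at site $i$ as an integral over a multiplier $\kappa_i$ of $R_i^2$. The spin integral is then Gaussian and produces $\det(\diag\kappa-W)^{-M/2}$. For compact spheres the multipliers run over complex contours, but for the hyperbolic real form they turn out to be real, with a positive density. This paragraph is only heuristic. The precise statement is proved in Lemma \ref{density}.

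\subsection{The $H^{2|2n}$ model}

Let $\Lambda$ be a finite set with couplings $W_{ij}=W_{ji}\ge0$, $W_{ii}=0$, and fields $h_i\ge0$. We add a vertex $o$ and put $W_{io}=W_{oi}=h_i$. The set of pairs $\{i,j\}\subset\Lambda\cup\{o\}$ with $W_{ij}>0$ is denoted by $E$. We always assume that the graph $(\Lambda\cup\{o\},E)$ is connected. The symbol $W$ stands for the $\Lambda\times\Lambda$ matrix, and $(\cdot,\cdot)$ for the Euclidean inner product.

Let $n\ge1$. A spin is a supervector $u=(z,x,y,\xi^1,\eta^1,\cdots,\xi^n,\eta^n)$, so from now on
\[
M=3-2n .
\]
It is subject to $u\cdot u=-1$ and $z>0$, where
\[
u\cdot\tilde u=-z\tilde z+x\tilde x+y\tilde y+\sum_{\alpha=1}^n(\xi^\alpha\tilde\eta^\alpha+\tilde\xi^\alpha\eta^\alpha).
\]
The expectation $\langle\cdot\rangle$ is the normalized invariant integral over $(H^{2|2n})^\Lambda$ with weight
\[
\exp\Big(\sum_{\{i,j\}\subset\Lambda}W_{ij}(u_i\cdot u_j+1)-\sum_{i\in\Lambda}h_i(z_i-1)\Big).
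\]

For $\kappa\in\mR^\Lambda$ and $\varphi\in(0,\infty)^\Lambda$ define
\begin{equation}
\label{defkappa}
H(\kappa)=\diag\kappa-W,\qquad \kappa_i(\varphi)=\frac{1}{\varphi_i}\Big(h_i+\sum_{j\in\Lambda}W_{ij}\varphi_j\Big),\qquad H_\varphi=H(\kappa(\varphi)).
\end{equation}
Thus $H_\varphi\varphi=h$. Such a vector $\varphi$ is always extended by $\varphi_o=1$.

We use the horospherical representation of the model, see \cite{DSZ} for $n=1$ and \cite{Cr}, \cite[Section 1.1]{DDF} for general $n$. It states that the variables $\psi_i=e^{t_i}=z_i+x_i$ are distributed according to the probability measure
\begin{equation}
\label{tmeasure}
\mP(dt)\;\propto\;\exp\Big(-\sum_{\{i,j\}\in E}W_{ij}\cosh(t_i-t_j)\Big)\,(\det H_\psi)^{n-\frac12}\prod_{i\in\Lambda}dt_i ,
\end{equation}
where $t_o=0$. With $G=H_\psi^{-1}$ and $\mE$ the expectation for $\mP$, the magnetization and the two-point function are
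\begin{equation}
\label{observables}
\langle z_i\rangle=\mE[\psi_i],\qquad \langle y_iy_j\rangle=\mE[G_{ij}].
\end{equation}
The second quantity is also the fermionic two-point function studied in \cite{DDF}. All proofs below concern the measure \eqref{tmeasure}, so the reader may take \eqref{tmeasure} and \eqref{observables} as the definition of the model.

\subsection{Electrical networks}

Expanding both sides shows that, for every matrix $H=H(\kappa)$ and all $a,f\in\mR^\Lambda$,
\begin{equation}
\label{ground}
(af,H\,af)=\sum_{\{i,j\}\subset\Lambda}W_{ij}a_ia_j(f_i-f_j)^2+\sum_{i\in\Lambda}a_i(Ha)_if_i^2 .
\end{equation}
Here $af$ is the pointwise product. For $\varphi\in(0,\infty)^\Lambda$, and with $f_o=0$, this gives
\begin{equation}
\label{dirform}
(\varphi f,H_\varphi\,\varphi f)=\cD_\varphi(f):=\sum_{\{i,j\}\in E}W_{ij}\varphi_i\varphi_j(f_i-f_j)^2 .
\end{equation}
Let $\cK$ be the open convex set of all $\kappa$ for which $H(\kappa)$ is positive definite.

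\begin{lemma}
\label{bijection}
The map $\varphi\mapsto\kappa(\varphi)$ is a diffeomorphism from $(0,\infty)^\Lambda$ onto $\cK$, with inverse $\kappa\mapsto H(\kappa)^{-1}h$. On $\cK$, the entries of $H(\kappa)^{-1}$ are non-negative and non-increasing in each $\kappa_i$.
\end{lemma}
\begin{proof}
By \eqref{dirform} and connectedness, $H_\varphi$ is positive definite. Conversely, let $\kappa\in\cK$ and $D=\diag\kappa$. The symmetric matrix $D^{-1/2}WD^{-1/2}$ has non-negative entries and its largest eigenvalue is less than $1$. By the Perron--Frobenius theorem that eigenvalue is its spectral radius. Hence
\[
H(\kappa)^{-1}=\sum_{r\ge0}(D^{-1}W)^rD^{-1}.
\]
This proves the last claim. By connectedness it also shows that $\varphi=H(\kappa)^{-1}h$ has positive entries, and then $\kappa=\kappa(\varphi)$.
\end{proof}

A flow is an antisymmetric function $\theta_{ij}$ on the edges in $E$. Its divergence at $i\in\Lambda$ is $(\dv\theta)_i=\sum_{j\in\Lambda\cup\{o\}}\theta_{ij}$. A unit flow from $k\in\Lambda$ is a flow with divergence $\delta_k$. By \eqref{dirform}, the matrix $(\diag\varphi)H_\varphi(\diag\varphi)$ is the Laplacian of the network with conductances $W_{ij}\varphi_i\varphi_j$, grounded at $o$. Thomson's principle, see \cite[Chapter 2]{LP}, therefore reads
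\begin{equation}
\label{thomson}
(f,H_\varphi^{-1}f)=\min_{\dv\theta=\varphi f}\;\sum_{\{i,j\}\in E}\frac{\theta_{ij}^2}{W_{ij}\varphi_i\varphi_j}.
\end{equation}
The effective resistance between $k$ and $o$ is
\[
\rho_\varphi(k)=\varphi_k^{-2}\,(H_\varphi^{-1})_{kk}.
\]
The principles of Thomson and Dirichlet express it as
\begin{equation}
\label{principles}
\rho_\varphi(k)=\min_{\dv\theta=\delta_k}\;\sum_{\{i,j\}\in E}\frac{\theta_{ij}^2}{W_{ij}\varphi_i\varphi_j},\qquad\quad
\frac{1}{\rho_\varphi(k)}=\min_{f_k=1,\;f_o=0}\cD_\varphi(f).
\end{equation}

Since the graph is connected, the density in \eqref{tmeasure} decays faster than any exponential of $|t|$. All Laurent polynomials in $\psi$ are thus integrable. By \eqref{principles}, the quantities $\rho_\psi(k)^{\pm1}$, $G_{kk}^{\pm1}$ and $G_{kl}\le(G_{kk}G_{ll})^{1/2}$ are bounded by such polynomials. Every expectation below is therefore finite.

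\subsection{The spherical model}

We need the spherical model of Berlin and Kac \cite{BK} in the version with one constraint per site, see \cite{Kn}.

\begin{lemma}
\label{sphexists}
For every $N>0$ there is a unique $\kappa\in\cK$ such that $H=H(\kappa)$ satisfies
\begin{equation}
\label{spheq}
(H^{-1}h)_k^2+N\,(H^{-1})_{kk}=1\qquad\mbox{for all }k\in\Lambda .
\end{equation}
\end{lemma}
\begin{proof}
The solutions are the critical points of the strictly convex function
\[
\kappa\mapsto\operatorname{tr}H-N\log\det H+(h,H^{-1}h)
\]
on $\cK$. This function is at least $\sum_\lambda(\lambda-N\log\lambda)$, where $\lambda$ runs over the eigenvalues of $H$. Its sublevel sets are therefore compact, and it has exactly one critical point.
\end{proof}

\begin{definition}
\label{defsph}
The magnetization of the spherical model with parameter $N$ is the vector $\sigma^{(N)}=H^{-1}h\in(0,1)^\Lambda$, with $H$ as in Lemma \ref{sphexists}.
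\end{definition}

In terms of resistances, equation \eqref{spheq} says that $\sigma=\sigma^{(N)}$ satisfies
\begin{equation}
\label{sphres}
\sigma_k^{-2}=1+N\rho_\sigma(k)\qquad\mbox{for all }k\in\Lambda .
\end{equation}

\section{The dual description of the model}
\label{secdual}

For the nearest neighbour model on $\mZ^d$ with $d\ge3$ and $n\ge3$, the work cited in the introduction leaves three problems.
\begin{itemize}
\item \textbf{P1}: Is the orthosymplectic symmetry spontaneously broken at low temperature, and is there a massless mode?
\item \textbf{P2}: How far does the phase with exponential decay extend, and where is the transition?
\item \textbf{P3}: What is the limit of the model as $n\to\infty$?
\end{itemize}
Problem \textbf{P1} is settled by Theorems \ref{magn} and \ref{goldstone}, problem \textbf{P2} up to a bounded error by Corollary \ref{critical}, and problem \textbf{P3} by Corollary \ref{largen}. The tools are developed in this section, on an arbitrary finite graph. We write
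\[
N_+=4-M=2n+1,\qquad N_-=-2-M=2n-5 .
\]

\begin{lemma}
\label{density}
Under $\mP$, the vector $\kappa=\kappa(\psi)$ has a density on $\cK$ proportional to
\[
\det H(\kappa)^{-M/2}\,\exp\Big(-\frac12\sum_{i\in\Lambda}\kappa_i-\frac12\,(h,H(\kappa)^{-1}h)\Big).
\]
\end{lemma}
\begin{proof}
Differentiating $H(\kappa)\psi=h$ gives $d\kappa=-(\diag\psi)^{-1}H_\psi(\diag\psi)\,dt$. The Jacobian of $t\mapsto\kappa$ thus has absolute value $\det H_\psi$, and the power of the determinant becomes $n-\frac32=-\frac M2$. Furthermore, \eqref{defkappa} gives
\[
\sum_{i\in\Lambda}\kappa_i+(h,\psi)=2\sum_{\{i,j\}\in E}W_{ij}\cosh(t_i-t_j).
\]
The claim now follows from Lemma \ref{bijection}.
\end{proof}

Fix $k\in\Lambda$ and let $\mE_k$ be the conditional expectation given $(\kappa_i)_{i\ne k}$.

\begin{lemma}
\label{onesite}
Put $X=1/G_{kk}$ and $w=X\psi_k>0$. The quantities $w$, $\kappa_k-X$ and $XG_{lk}$ for $l\in\Lambda$ depend only on $(\kappa_i)_{i\neq k}$. Given these variables, $X$ has a density on $(0,\infty)$ proportional to $p_X(w)e^{-X/2}$. The moments $I_s=\mE_k[X^s]$ satisfy
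\begin{equation}
\label{recurrence}
I_s=(2s-M)\,I_{s-1}+w^2I_{s-2}\qquad\mbox{for all }s\in\mR .
\end{equation}
\end{lemma}
\begin{proof}
Let $H'$ and $h'$ be the restrictions of $H=H(\kappa)$ and $h$ to $\Lambda\setminus\{k\}$, and let $b=(W_{ik})_{i\ne k}$. The Schur complement formulas give
\[
X=\kappa_k-(b,H'^{-1}b),\qquad w=h_k+(b,H'^{-1}h'),\qquad XG_{lk}=(H'^{-1}b)_l\quad(l\ne k),
\]
\[
\det H=X\det H',\qquad (h,H^{-1}h)=(h',H'^{-1}h')+\frac{w^2}{X}.
\]
Moreover, $H$ is positive definite if and only if $H'$ is positive definite and $X>0$. The conditional density can now be read off from Lemma \ref{density}.

Since $w>0$, integration by parts produces no boundary terms, so
\[
\int_0^\infty X^sp_X(w)\,e^{-X/2}\,dX=\int_0^\infty 2\,\partial_X\big(X^sp_X(w)\big)\,e^{-X/2}\,dX .
\]
Inserting \eqref{heat} yields \eqref{recurrence}.
\end{proof}

In the notation of this lemma,
\begin{equation}
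\label{dictionary}
\psi_k=\frac wX,\qquad G_{kk}=\frac1X,\qquad\rho_\psi(k)=\frac X{w^2}.
\end{equation}
The case $s=0$ of \eqref{recurrence} is therefore the sum rule
\begin{equation}
\label{sumrule}
\mE[\psi_k^2]+(2n-3)\,\mE[G_{kk}]=1 .
\end{equation}
The case $s=-1$, together with $I_{-3}\ge I_{-1}I_{-2}$ from H\"older's inequality, gives
\begin{equation}
\label{minusone}
I_{-1}\,(1-w^2I_{-2})\;\ge\;N_-\,I_{-2}.
\end{equation}

\begin{remark}
For $s=0$, the recurrence states that $\Phi(w)=\int_0^\infty p_X(w)e^{-X/2}dX$ satisfies $\nabla^2\Phi=\Phi$. This is the Laplace transformed version of the relation $T[R^2f]=T[f]$ in subsection \ref{subsuper}. The sum rule \eqref{sumrule} has the form of \eqref{spheq}, but it is not a closed equation for the moments of $\psi$. The values $s=2$ and $s=-1$ are special because they involve $\rho_\psi(k)$ and $1/\rho_\psi(k)$ with no further factor. The principles \eqref{principles} can then be applied under the expectation.
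\end{remark}

Let $F$ be either the constant $1$ or the function $\psi_l^2$ for some $l\in\Lambda$. For $i\in\Lambda\cup\{o\}$ define
\begin{equation}
\label{defYQ}
Y_i=\frac{\mE[F\psi_i^{-2}]}{\mE[F]},\qquad Q_i=\mE[\psi_i^2].
\end{equation}
In particular $Y_o=Q_o=1$. The choice $F=\psi_l^2$ is needed only for Theorem \ref{goldstone}.

\begin{lemma}
\label{closed}
Let $k\in\Lambda$.

(i) For $n\ge1$ and every unit flow $\theta$ from $k$,
\[
Y_k\;\le\;1+N_+\sum_{\{i,j\}\in E}\frac{\theta_{ij}^2}{W_{ij}}\sqrt{Y_iY_j}.
\]

(ii) For $n\ge3$ we have $Q_k<1$, and for every $f$ with $f_k=1$ and $f_o=0$,
\[
N_-\,\frac{Q_k}{1-Q_k}\;\le\;\sum_{\{i,j\}\in E}W_{ij}\sqrt{Q_iQ_j}\,(f_i-f_j)^2 .
\]
\end{lemma}
\begin{proof}
(i) Condition on $(\kappa_i)_{i\ne k}$. By \eqref{recurrence} with $s=2$, the polynomial $P(X)=X^2-N_+X-w^2$ satisfies $\mE_k[P(X)]=0$. It has one positive root $X_0$, and it is negative on $(0,X_0)$ and positive on $(X_0,\infty)$. By Lemma \ref{bijection}, $F$ is a non-increasing function of $X$. Therefore
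\[
\mE_k[F\,P(X)]=\mE_k\big[(F(X)-F(X_0))\,P(X)\big]\le0 .
\]
Dividing by $w^2$, using \eqref{dictionary} and taking expectations, we find
\[
\mE[F\psi_k^{-2}]\le\mE[F]+N_+\,\mE[F\rho_\psi(k)].
\]
Now bound $\rho_\psi(k)$ by inserting $\theta$ in \eqref{principles}. The Cauchy--Schwarz inequality gives $\mE[F\psi_i^{-1}\psi_j^{-1}]\le\mE[F]\sqrt{Y_iY_j}$, and (i) follows.

(ii) Put $q=\mE_k[\psi_k^2]=w^2I_{-2}$. Since $N_->0$, inequality \eqref{minusone} shows that $q<1$ and
\[
\mE_k\left[\frac1{\rho_\psi(k)}\right]=w^2I_{-1}\ge N_-\,\frac q{1-q}.
\]
The function $q/(1-q)$ is convex on $[0,1)$ and $\mE[q]=Q_k$. Jensen's inequality and \eqref{principles} therefore give
\[
N_-\,\frac{Q_k}{1-Q_k}\le\mE\left[\frac1{\rho_\psi(k)}\right]\le\mE[\cD_\psi(f)].
\]
It remains to use $\mE[\psi_i\psi_j]\le\sqrt{Q_iQ_j}$.
\end{proof}

\section{Comparison with the spherical model}

We now apply Lemma \ref{closed} to the current and the voltage of the spherical model, and conclude by a maximum principle.

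\begin{theorem}
\label{comparison}
Consider the $H^{2|2n}$ model with arbitrary couplings $W_{ij}\ge0$ and fields $h_i\ge0$ such that $(\Lambda\cup\{o\},E)$ is connected. For all $k\in\Lambda$,
\[
\sigma^{(2n+1)}_k\;\le\;\mE[\psi_k^{-2}]^{-1/2}\;\le\;\langle z_k\rangle\;\le\;\mE[\psi_k^2]^{1/2}\;\le\;\sigma_k^{(2n-5)} .
\]
The last inequality holds for $n\ge3$ and the others for $n\ge1$.
\end{theorem}
\begin{proof}
The two inequalities in the middle follow from \eqref{observables} and Jensen's inequality.

For the first inequality take $F=1$ and $\sigma=\sigma^{(N_+)}$. Let $\lambda$ be the maximum of $Y_i\sigma_i^2$ over $\Lambda\cup\{o\}$. We have to show that $\lambda\le1$, which is clear if the maximum is attained at $o$. Suppose it is attained at $k\in\Lambda$. Apply Lemma \ref{closed}(i) to the unit flow which realizes $\rho_\sigma(k)$ in \eqref{principles}. Since $\sqrt{Y_iY_j}\le\lambda/(\sigma_i\sigma_j)$, equation \eqref{sphres} gives
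\[
\lambda\sigma_k^{-2}=Y_k\le1+\lambda N_+\rho_\sigma(k)=1+\lambda\sigma_k^{-2}-\lambda .
\]
Hence $\lambda\le1$.

For the last inequality take $\sigma=\sigma^{(N_-)}$, and let $\lambda$ be the maximum of $Q_i/\sigma_i^2$ over $\Lambda\cup\{o\}$. Again we may suppose that it is attained at $k\in\Lambda$. Apply Lemma \ref{closed}(ii) to the function which realizes $1/\rho_\sigma(k)$ in \eqref{principles}. Since $\sqrt{Q_iQ_j}\le\lambda\sigma_i\sigma_j$, equation \eqref{sphres} gives
\[
N_-\,\frac{Q_k}{1-Q_k}\le\frac{\lambda}{\rho_\sigma(k)}=N_-\,\frac{\lambda\sigma_k^2}{1-\sigma_k^2}=N_-\,\frac{Q_k}{1-\sigma_k^2}.
\]
As $Q_k>0$, this implies $Q_k\le\sigma_k^2$. Hence $\lambda\le1$.
\end{proof}

\begin{remark}
The measure \eqref{tmeasure} is defined for real $n$, and integrality has not been used. Here and below, the statements for $n\ge3$ hold for all real $n>5/2$.
\end{remark}

\section{The phase transition on $\mZ^d$}

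In this section $d\ge3$ and $\beta>0$. The operator $-\Delta$ on $\mZ^d$ has symbol $\omega(p)=2\sum_{a=1}^d(1-\cos p_a)$. For $\mu\ge0$ put
\[
\Gamma_\mu(j)=(-\beta\Delta+\mu)^{-1}(0,j)=\int_{[-\pi,\pi]^d}\frac{\cos(p\cdot j)}{\beta\omega(p)+\mu}\,\frac{dp}{(2\pi)^d}.
\]
The Green function of $-\Delta$ is $\cG=\beta\Gamma_0$, and $g_d=\cG(0)$. For instance $g_3\approx0.2527$. As $\mu$ runs from $0$ to $\infty$, the value $\Gamma_\mu(0)$ decreases continuously from $g_d/\beta$ to $0$. We will use the identity
\begin{equation}
\label{energy}
\beta\|\nabla\Gamma_\mu\|^2+\mu\|\Gamma_\mu\|^2=\Gamma_\mu(0)\qquad(\mu>0),
\end{equation}
in which $\nabla$ is the lattice gradient and the norms are those of $\ell^2$.

\subsection{The magnetization}

\begin{definition}
\label{defseq}
A sequence of models on finite sets $\Lambda_L\subset\mZ^d$ is a $(\beta,\varepsilon)$-sequence if every $i\in\mZ^d$ has the following properties for all large $L$. The site $i$ and its neighbours belong to $\Lambda_L$, the field is $h_i=\varepsilon$, and for $j\in\Lambda_L$ the coupling $W_{ij}$ equals $\beta$ if $|i-j|=1$ and $0$ otherwise.
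\end{definition}

Growing boxes with free, periodic or wired boundary conditions are examples. Quantities belonging to the model on $\Lambda_L$ will carry an index $L$.

For $N,\varepsilon>0$ let $m_N(\beta,\varepsilon)$ be the solution $m>0$ of
\begin{equation}
\label{state}
m^2+N\,\Gamma_{\varepsilon/m}(0)=1 .
\end{equation}
It exists, is unique and is less than $1$, because the left-hand side increases continuously from $0$ and exceeds $1$ at $m=1$. The solution is increasing in $\varepsilon$ and satisfies $m^2\ge1-Ng_d/\beta$. If its limit as $\varepsilon\downarrow0$ is positive, then \eqref{state} forces equality in the limit. Therefore
\begin{equation}
\label{spont}
\lim_{\varepsilon\downarrow0}m_N(\beta,\varepsilon)^2=\left(1-\frac{Ng_d}{\beta}\right)_+ .
\end{equation}

We also need an approximation of flows on $\mZ^d\cup\{o\}$. Every square summable unit flow from $0$ is an $\ell^2$-limit of finitely supported unit flows from $0$. Indeed, set the flow equal to zero on the lattice edges outside a large box, and define its values on the edges $\{i,o\}$ by the divergence condition. These flows converge because the lattice divergence is bounded on $\ell^2$.

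\begin{theorem}
\label{magn}
Consider a $(\beta,\varepsilon)$-sequence with $\varepsilon>0$, and let $k\in\mZ^d$.

(i) Let $n\ge1$, and let $F=1$ or $F=\psi_l^2$ with $l\in\mZ^d$ fixed. Then
\[
\limsup_{L\to\infty}Y_{k,L}\le m_{2n+1}(\beta,\varepsilon)^{-2},\qquad
\liminf_{L\to\infty}\,\langle z_k\rangle_L\ge m_{2n+1}(\beta,\varepsilon).
\]

(ii) Let $n\ge3$. Then
\[
\limsup_{L\to\infty}Q_{k,L}\le m_{2n-5}(\beta,\varepsilon)^{2},\qquad
\limsup_{L\to\infty}\,\langle z_k\rangle_L\le m_{2n-5}(\beta,\varepsilon).
\]
Consequently, for $n\ge3$, every limit point $m$ of $\langle z_k\rangle_L$, as first $L\to\infty$ and then $\varepsilon\downarrow0$, satisfies
\begin{equation}
\label{magbounds}
\left(1-\frac{(2n+1)g_d}{\beta}\right)_+\le m^2\le\left(1-\frac{(2n-5)g_d}{\beta}\right)_+ .
\end{equation}
\end{theorem}
\begin{proof}
(i) Apply Lemma \ref{closed}(i) to the flow which uses only the edge $\{k,o\}$. For large $L$ this gives $Y_{k,L}\le1+N_+\varepsilon^{-1}\sqrt{Y_{k,L}}$. Hence
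\[
S=\sup_{k\in\mZ^d}\;\limsup_{L\to\infty}Y_{k,L}
\]
is finite. We may assume $S>0$, and we put $v=S^{-1/2}$ and $\mu=\varepsilon/v$.

Let $\theta$ be a finitely supported unit flow from $0$. Apply Lemma \ref{closed}(i) to its translate by $k$, let $L\to\infty$ and take the supremum over $k$. The result is
\[
\frac1{v^2}\le1+\frac{N_+}{v^2}\Big(\frac1\beta\sum_{\{i,j\}\subset\mZ^d}\theta_{ij}^2+\frac1\mu\sum_{i\in\mZ^d}\theta_{io}^2\Big).
\]
By approximation, this holds for the square summable unit flow
\[
\theta_{ij}=\beta\big(\Gamma_\mu(i)-\Gamma_\mu(j)\big)\quad(|i-j|=1),\qquad\theta_{io}=\mu\,\Gamma_\mu(i).
\]
With \eqref{energy} we obtain $1\le v^2+N_+\Gamma_{\varepsilon/v}(0)$. Comparison with \eqref{state} gives $v\ge m_{N_+}(\beta,\varepsilon)$. The bound on $\langle z_k\rangle_L$ follows from the case $F=1$ and Jensen's inequality.

(ii) Define $v\in[0,1]$ by $v^2=\sup_k\limsup_LQ_{k,L}$. We may assume $v>0$, and we put $\mu=\varepsilon/v$. Let $f$ be a finitely supported function on $\mZ^d$ with $f_0=1$. Applying Lemma \ref{closed}(ii) to its translates shows that $v<1$ and
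\[
N_-\,\frac{v^2}{1-v^2}\le v^2\left(\beta\|\nabla f\|^2+\mu\|f\|^2\right).
\]
Let $f$ tend to $\Gamma_\mu/\Gamma_\mu(0)$ in $\ell^2$. By \eqref{energy}, the right-hand side tends to $v^2/\Gamma_\mu(0)$. Thus $v^2+N_-\Gamma_{\varepsilon/v}(0)\le1$, which gives $v\le m_{N_-}(\beta,\varepsilon)$. The bound on $\langle z_k\rangle_L$ again follows from Jensen's inequality.

Finally, \eqref{magbounds} follows from \eqref{spont}.
\end{proof}

\subsection{The disordered phase}

For $\beta<Ng_d$ let $\mu_N(\beta)>0$ be the solution of $N\Gamma_\mu(0)=1$. For $\beta\ge Ng_d$ put $\mu_N(\beta)=0$.

\begin{theorem}
\label{decay}
Let $n\ge3$, $\beta<(2n-5)g_d$ and $\mu=\mu_{2n-5}(\beta)$. Consider any finite $\Lambda\subset\mZ^d$ with nearest neighbour couplings $\beta$, and any fields $h_i\ge0$ for which $(\Lambda\cup\{o\},E)$ is connected. Then, for all $k,l\in\Lambda$,
\[
0\le\langle y_ky_l\rangle\le\mE[G_{kl}^2]^{1/2}\le\Gamma_\mu(k-l)\le\frac1\mu\left(1+\frac{\mu}{2d\beta}\right)^{-|k-l|_1}.
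\]
\end{theorem}
\begin{proof}
The first two inequalities follow from \eqref{observables} and Lemma \ref{bijection}. The last one follows from the random walk expansion of $\Gamma_\mu$. To prove the third, fix $l$ and put
\[
a_i=G_{il}\quad(i\in\Lambda),\qquad\gamma_i=\Gamma_\mu(i-l)>0\quad(i\in\mZ^d).
\]
Let $\lambda$ be the maximum of $\mE[a_i^2]/\gamma_i^2$ over $\Lambda$, and let $k$ be a site where it is attained. We show that $\lambda\le1$.

By Lemma \ref{onesite}, $Xa_k$ depends only on $(\kappa_i)_{i\ne k}$, where $X=1/G_{kk}$. By \eqref{minusone} we have $I_{-1}\ge N_-I_{-2}$. Multiplying by $(Xa_k)^2$ and taking expectations gives
\begin{equation}
\label{step1}
N_-\,\mE[a_k^2]\le\mE[Xa_k^2].
\end{equation}

Define a positive function on $\mZ^d$ by
\[
f_i=\frac{\gamma_k\,\Gamma_\mu(i-k)}{\gamma_i\,\Gamma_\mu(0)},
\]
so that $f_k=1$. The Cauchy--Schwarz inequality gives $c_k^2\le G_{kk}\,(c,H_\psi c)$ for all $c\in\mR^\Lambda$. We take $c=af$ and use \eqref{ground} with $H_\psi a=\delta_l$. This yields
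\begin{equation}
\label{step2}
Xa_k^2\le\beta\sum_{\{i,j\}\subset\Lambda,\;|i-j|=1}a_ia_j(f_i-f_j)^2+a_lf_l^2 .
\end{equation}

Identity \eqref{ground} also holds on $\mZ^d$ for the operator $-\beta\Delta+\mu$, the vector $\gamma$ and finitely supported functions. Apply it to the truncations of $f$ to growing boxes. Since $\gamma f\in\ell^2$, Fatou's lemma gives
\begin{equation}
\label{step3}
\beta\sum_{\{i,j\}\subset\mZ^d,\;|i-j|=1}\gamma_i\gamma_j(f_i-f_j)^2+\gamma_lf_l^2\le\big(\gamma f,(-\beta\Delta+\mu)\gamma f\big)=\frac{\gamma_k^2}{\Gamma_\mu(0)}=N_-\gamma_k^2 .
\end{equation}

We have $\mE[a_ia_j]\le\lambda\gamma_i\gamma_j$. The sum rule \eqref{sumrule} gives $\mE[a_l]\le1/(2n-3)\le1/N_-=\gamma_l$. Combining \eqref{step1}, \eqref{step2} and \eqref{step3}, we obtain
\[
\lambda N_-\gamma_k^2\le\lambda\left(N_-\gamma_k^2-\gamma_lf_l^2\right)+\gamma_lf_l^2 .
\]
Since $\gamma_lf_l^2>0$, it follows that $\lambda\le1$.
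\end{proof}

Now consider the boxes $[-L,L]^d\cap\mZ^d$ with free boundary conditions and uniform field $\varepsilon$, which is the setting of \cite{DDF}. Call $\beta$ disordered if $\langle y_ky_l\rangle_L$ decays exponentially in $|k-l|$, uniformly in $L$ and $\varepsilon>0$. Call $\beta$ ordered if
\[
\liminf_{\varepsilon\downarrow0}\;\liminf_{L\to\infty}\;\langle z_0\rangle_L>0 .
\]
These properties exclude each other, because $\psi=Gh$ implies $\langle z_0\rangle_L=\varepsilon\sum_l\langle y_0y_l\rangle_L$. Let $\beta_c^-$ be the infimum of the values of $\beta$ which are not disordered, and let $\beta_c^+$ be the supremum of those which are not ordered. Theorems \ref{magn} and \ref{decay} give the following answer to problem \textbf{P2}.

\begin{corollary}
\label{critical}
For all $d\ge3$ and $n\ge3$ the $H^{2|2n}$ model on $\mZ^d$ has a phase transition, and
\[
(2n-5)\,g_d\le\beta_c^-\le\beta_c^+\le(2n+1)\,g_d .
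\]
\end{corollary}

\subsection{The ordered phase}

Let $B_r=[-r,r]^d\cap\mZ^d$. For the massless free field, the sum of the two-point function over $B_r\times B_r$ has order $r^{d+2}$. For a summable two-point function it has order at most $r^d$. The next theorem shows that the first behaviour occurs everywhere above the window \eqref{window}, on all scales $r\le\varepsilon^{-1/2}$. Averaged bounds of this type were obtained in \cite{DSZ} for $n=1$ and large $\beta$.

\begin{theorem}
\label{goldstone}
Let $n\ge2$, $\beta>(2n+1)g_d$ and $m_*=(1-(2n+1)g_d/\beta)^{1/2}$. There are constants $c,C>0$, depending only on $d$, such that for every $(\beta,\varepsilon)$-sequence with $\varepsilon>0$ and every integer $r\ge1$,
\[
\frac{c\,m_*^2\,r^{d+2}}{\beta+\varepsilon r^2}\le\liminf_{L\to\infty}\sum_{k,l\in B_r}\langle y_ky_l\rangle_L\le\limsup_{L\to\infty}\sum_{k,l\in B_r}\langle y_ky_l\rangle_L\le\frac{C\,r^{d+2}}{m_*^2\,\beta}.
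\]
\end{theorem}
\begin{proof}
Let $\chi$ be the indicator function of $B_r$, so that the sum equals $\mE_L[(\chi,G\chi)]$. Since $n\ge2$, equation \eqref{sumrule} gives $\mE_L[\psi_i^2]\le1$. Recall also that $m_{2n+1}(\beta,\varepsilon)\ge m_*$.

For the lower bound choose $f:\mZ^d\to[0,1]$ equal to $1$ on $B_r$, supported in $B_{2r}$, and with $|\nabla f|\le1/r$. Since $H_\psi$ is positive definite, \eqref{dirform} shows that for every $s>0$,
\[
(\chi,G\chi)\ge2s\,(\chi,\psi f)-s^2\,\cD_\psi(f).
\]
Take expectations and use Theorem \ref{magn}(i). This gives
\[
\liminf_{L\to\infty}\mE_L[(\chi,G\chi)]\ge2s\,m_*|B_r|-s^2\left(\beta\|\nabla f\|^2+\varepsilon\|f\|^2\right).
\]
We have $\|\nabla f\|^2=O(r^{d-2})$ and $\|f\|^2=O(r^d)$. Optimizing over $s$ proves the lower bound.

For the upper bound, Theorem \ref{magn}(i) with $F=\psi_l^2$ and the Cauchy--Schwarz inequality give
\begin{equation}
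\label{mixed}
\limsup_{L\to\infty}\mE_L\left[\frac{\psi_l^2}{\psi_i\psi_j}\right]\le\frac1{m_*^2}\qquad\mbox{for }l\in\mZ^d\mbox{ and }i,j\in\mZ^d\cup\{o\}.
\end{equation}
Let $\theta$ be a finitely supported unit flow from $0$, and let $\theta^l$ be its translate by $l$. The flow $\sum_{l\in B_r}\psi_l\theta^l$ has divergence $\psi\chi$, so it can be inserted in \eqref{thomson}. Minkowski's inequality and \eqref{mixed} then yield
\[
\limsup_{L\to\infty}\mE_L[(\chi,G\chi)]\le\frac1{m_*^2}\sum_{\{i,j\}}\frac1{W_{ij}}\Big(\sum_{l\in B_r}|\theta^l_{ij}|\Big)^2 .
\]
Here the sum runs over the lattice edges, with weight $\beta$, and the edges $\{i,o\}$, with weight $\varepsilon$. The right-hand side is continuous in $\theta\in\ell^2$. We may therefore take the unit flow given by $\theta_{ij}=\cG(i)-\cG(j)$ and $\theta_{io}=0$.

This flow satisfies $|\theta_{ij}|=O((1+|i|)^{1-d})$, see \cite[Section 4.3]{LL}. The inner sum is thus $O(r)$ for $i\in B_{2r}$ and $O(r^d|i|^{1-d})$ for $i\notin B_{2r}$. Since $d\ge3$, the sum of its squares is $O(r^{d+2})$.
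\end{proof}

Together with Theorem \ref{magn}, this answers problem \textbf{P1}.

\subsection{Zero field and the limit $n\to\infty$}

The target is not compact, so in zero field the model is defined by freezing one spin. Let $T_L=(\mZ/L\mZ)^d$ with $L\ge3$ and nearest neighbour couplings $\beta$. Freezing $u_0=(1,0,\cdots,0)$ gives the model on $\Lambda=T_L\setminus\{0\}$ in which the site $0$ plays the role of $o$. The invariant two-point function is
\[
\tau_L(k)=\langle-u_0\cdot u_k\rangle=\langle z_k\rangle,\qquad k\ne0 .
\]
The two-point function of the spherical model on $\mZ^d$ is
\begin{equation}
\label{defS}
S_N(k)=1-N\int_{[-\pi,\pi]^d}\frac{1-\cos(p\cdot k)}{\beta\omega(p)+\mu_N(\beta)}\,\frac{dp}{(2\pi)^d}=\left(1-\frac{Ng_d}\beta\right)_++N\,\Gamma_{\mu_N(\beta)}(k).
\end{equation}

\begin{theorem}
\label{zerofield}
For $n\ge3$, $\beta>0$ and $k\in\mZ^d\setminus\{0\}$,
\[
S_{2n+1}(k)\le\liminf_{L\to\infty}\tau_L(k)\le\limsup_{L\to\infty}\tau_L(k)\le S_{2n-5}(k).
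\]
In particular there is long-range order if $\beta>(2n+1)g_d$ and exponential decay if $\beta<(2n-5)g_d$.
\end{theorem}
\begin{proof}
By Theorem \ref{comparison} it suffices to show that $\sigma_k^{(N)}\to S_N(k)$ as $L\to\infty$, for every $N>0$.

There is a unique $\nu_L>0$ for which the matrix $A=(-\beta\Delta+\nu_L)^{-1}$ on $T_L$ has diagonal entries $1/N$, and $\nu_L\le N$. Let $H$ be the restriction of $A^{-1}$ to $\Lambda$. The Schur complement formulas give
\[
(H^{-1}h)_k=\frac{A_{0k}}{A_{00}}=NA_{0k},\qquad(H^{-1})_{kk}=A_{kk}-\frac{A_{0k}^2}{A_{00}}=\frac{1-(NA_{0k})^2}{N}.
\]
Thus $H$ solves \eqref{spheq}, and
\[
\sigma_k^{(N)}=NA_{0k}=1-\frac N{L^d}\sum_p\frac{1-\cos(p\cdot k)}{\beta\omega(p)+\nu_L},
\]
where $p$ runs over the dual torus.

Let $\nu$ be a limit point of $\nu_L$. If $\nu>0$, then convergence of Riemann sums gives $N\Gamma_\nu(0)=1$. If $\nu=0$, then Fatou's lemma gives $Ng_d\le\beta$. In both cases $\nu=\mu_N(\beta)$, so $\nu_L\to\mu_N(\beta)$. For fixed $k$ the summand above is bounded uniformly in $p$ and $L$, and it converges uniformly away from $p=0$. The normalized sum therefore converges to the integral in \eqref{defS}.
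\end{proof}

The quantity $\mu_N(\beta)/N$ is a continuous function of $b=\beta/N$ alone. By \eqref{defS}, the same is true of $S_N(k)$, and we denote this function by $S(b;k)$. The upper and lower bounds in \eqref{magbounds}, and those in Theorem \ref{zerofield}, have a common limit when $\beta/(2n)$ converges. This answers problem \textbf{P3}.

\begin{corollary}
\label{largen}
Let $d\ge3$, and let $n\to\infty$ with $\beta/(2n)\to b\in(0,\infty)$. For each $n$ choose any limit point $m$ as in Theorem \ref{magn} and any limit point $\tau(k)$ of $\tau_L(k)$. Then
\[
m\to\sqrt{\left(1-\frac{g_d}b\right)_+}\qquad\mbox{and}\qquad\tau(k)\to S(b;k).
\]
Thus the spontaneous magnetization and the invariant two-point function converge to those of the spherical model at every temperature, including the critical value $b=g_d$.
\end{corollary}

\begin{thebibliography}{99}

\bibitem{BCH}
R.~Bauerschmidt, N.~Crawford and T.~Helmuth,
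Percolation transition for random forests in $d\ge3$,
Invent. Math. 237 (2024), 445--540.

\bibitem{BCHS}
R.~Bauerschmidt, N.~Crawford, T.~Helmuth and A.~Swan,
Random spanning forests and hyperbolic symmetry,
Comm. Math. Phys. 381 (2021), 1223--1261.

\bibitem{BK}
T.~H.~Berlin and M.~Kac,
The spherical model of a ferromagnet,
Phys. Rev. 86 (1952), 821--835.

\bibitem{CJSSS}
S.~Caracciolo, J.~L.~Jacobsen, H.~Saleur, A.~D.~Sokal and A.~Sportiello,
Fermionic field theory for trees and forests,
Phys. Rev. Lett. 93 (2004), 080601.

\bibitem{Co}
K.~Coulembier,
The orthosymplectic supergroup in harmonic analysis,
arXiv:1202.0668.

\bibitem{Cr}
N.~Crawford,
Supersymmetric hyperbolic $\sigma$-models and bounds on correlations in two dimensions,
J. Stat. Phys. 184 (2021), article 32.

\bibitem{DDF}
M.~Disertori, J.~Dur\'an Fern\'andez and L.~Fresta,
Exponential decay of correlations at high temperature in $H^{2|2n}$ nonlinear sigma models,
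arXiv:2603.26157.

\bibitem{DS}
M.~Disertori and T.~Spencer,
Anderson localization for a supersymmetric sigma model,
Comm. Math. Phys. 300 (2010), 659--671.

\bibitem{DSZ}
M.~Disertori, T.~Spencer and M.~R.~Zirnbauer,
Quasi-diffusion in a 3D supersymmetric hyperbolic sigma model,
Comm. Math. Phys. 300 (2010), 435--486.

\bibitem{FSS}
J.~Fr\"ohlich, B.~Simon and T.~Spencer,
Infrared bounds, phase transitions and continuous symmetry breaking,
Comm. Math. Phys. 50 (1976), 79--95.

\bibitem{Kn}
H.~J.~F.~Knops,
Infinite spin dimensionality limit for nontranslationally invariant interactions,
J. Math. Phys. 14 (1973), 1918--1920.

\bibitem{Ku}
A.~J.~Kupiainen,
On the $1/n$ expansion,
Comm. Math. Phys. 73 (1980), 273--294.

\bibitem{LL}
G.~F.~Lawler and V.~Limic,
Random Walk: A Modern Introduction,
Cambridge University Press, 2010.

\bibitem{LW}
G.~Letac and J.~Weso{\l}owski,
Multivariate reciprocal inverse Gaussian distributions from the Sabot--Tarr\`es--Zeng integral,
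J. Multivariate Anal. 175 (2020), 104559.

\bibitem{LP}
R.~Lyons and Y.~Peres,
Probability on Trees and Networks,
Cambridge University Press, 2016.

\bibitem{STZ}
C.~Sabot, P.~Tarr\`es and X.~Zeng,
The vertex reinforced jump process and a random Schr\"odinger operator on finite graphs,
Ann. Probab. 45 (2017), 3967--3986.

\bibitem{SZ}
C.~Sabot and X.~Zeng,
A random Schr\"odinger operator associated with the vertex reinforced jump process on infinite graphs,
J. Amer. Math. Soc. 32 (2019), 311--349.

\bibitem{Se}
J.~Segura,
Bounds for ratios of modified Bessel functions and associated Tur\'an-type inequalities,
J. Math. Anal. Appl. 374 (2011), 516--528.

\bibitem{Zi}
M.~R.~Zirnbauer,
Fourier analysis on a hyperbolic supermanifold with constant curvature,
Comm. Math. Phys. 141 (1991), 503--522.

\end{thebibliography}

\end{document}
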